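# Small points on degenerating families of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a section of an abelian scheme of relative dimension $g\ge2$ over a curve defined over $\overline{\mathbb Q}$, and suppose that its multiples are dense in the generic fibre. Zhang's conjecture, which is the relative Bogomolov conjecture for curves, predicts that the Néron–Tate heights of the specializations of $P$ are bounded away from zero, with finitely many exceptions. We prove this for every $g$, unless a fixed multiple of $P$ has non-singular reduction at all finite places on all fibres. We obtain explicit families of simple abelian varieties, in every dimension, for which the conjecture holds.

## 0. Introduction

**0.1.** Let $S$ be a smooth irreducible curve over $\overline{\mathbb Q}$, with smooth completion $\bar S$. Let $\mathcal A\to S$ be an abelian scheme of relative dimension $g$, with generic fibre $A$, and let $L$ be a symmetric, rigidified, relatively ample line bundle. The theorem of the cube gives $L$ canonical metrics at all places, and hence a Néron–Tate height $\hat h$ on every fibre.

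A section $P$ determines a metrized line bundle $\bar L_P=P^*\bar L$. The intersection bundle of Deligne [De], which Ducrot [Du] constructs from a cube structure on the determinant of cohomology, extends to such metrized bundles [YZ]. The arithmetic degree of $\langle\bar L_P,\bar L_P\rangle$ is non-negative. When $\bar L_P$ has positive geometric degree, this number vanishes exactly when $\hat h(P(s_i))\to0$ along a sequence of distinct points $s_i$. This happens for $g=1$, because $P$ then has infinitely many torsion specializations.

**0.2.** Say that $P$ *generates* if its multiples are Zariski dense in $A$. The conjecture is that, for $g\ge2$ and $P$ generating, no such sequence exists. It was posed by Zhang [Zh] for simple $A$. In general it is the case of curves of the relative Bogomolov conjecture of Dimitrov, Gao and Habegger [DGH].

**0.3.** The weaker statement that $P$ has finitely many torsion specializations is due to Masser and Zannier [MZ]. Gao and Habegger [GH] extended it to bases of any dimension. For points of small height, DeMarco and Mavraki [DM] and Kühne [Kü] treated products of families of elliptic curves. They compare the measures attached to the different factors, a method which is unavailable when $A$ is simple. I know of no published case in which $A$ is simple and not isotrivial.

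**0.4.** A point of an abelian variety over $\overline{\mathbb Q}$ has *non-singular reduction* at a finite place if, over a number field where the reduction is semistable, it extends to a section of the identity component of the Néron model.

**Main theorem.** *Suppose that $g\ge2$ and that $P$ generates. Then at least one of the following holds.*

(a) *There is $\epsilon_0>0$ such that $\{s\in S(\overline{\mathbb Q}):\hat h(P(s))\le\epsilon_0\}$ is finite.*

(b) *There is an integer $n\ge1$ such that, for every $s\in S(\overline{\mathbb Q})$, the point $nP(s)$ has non-singular reduction at every finite place.*

Alternative (b) can often be excluded by inspecting one degenerate fibre. For example, (a) holds if $\mathcal A$ degenerates to $\mathbb G_m^g$ at some point and $P$ specializes to a point whose coordinates are not all algebraic units (§6).

The theorem falls short of the full conjecture. It says nothing about sections satisfying (b), and these include all sections of a family whose fibres have good reduction everywhere.

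**0.5.** The proof starts from the equidistribution of small points at a place of degeneration, an idea used by Gubler [Gu1] for a fixed abelian variety. It then follows the pattern of a transcendence proof, as in Masser's work on heights in families [Ma]. The stretched embedding $y\mapsto(y,My)$ is borrowed from David and Philippon [DP], and the zero estimate is modelled on Philippon's [Ph].

Two observations make these tools suffice. First, the tropicalization of $P$ is a rational curve defined over $\mathbb Q$, so its osculating hyperplanes at rational points are rational. This confines many multiples of $P$ to a thin slab. Their number is just too small for the usual zero estimate. Second, as curves in $\mathcal A$, the first $N$ multiples of $P$ have total degree of order $N^3$. A zero estimate which takes this degree into account gives a contradiction when $g\ge2$.

**0.6. Plan of the article.**

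1. An example, and the elementary lemma behind the method.
2. Reductions and a Cauchy inequality.
3. Uniformization over annuli and the distribution of small points.
4. A zero estimate.
5. Proof of the main theorem.
6. Applications.

## 1. An introductory example

Suppose that, over a $p$-adic annulus with coordinate $t$, the fibres of $\mathcal A$ are quotients of $\mathbb G_m^g$ by a lattice. Put $x=v(t)$, where $v(p)=1$. The valuations of the periods form a matrix $Q_x$, and those of the coordinates of $P$ form a vector $w(x)$. Both are affine in $x$. The position of $P$ in the real torus $\mathbb R^g/\mathbb Z^g$ is $b(x)=Q_x^{-1}w(x)$. For the Tate curve $\mathbb G_m/t^{\mathbb Z}$ and the constant point $p$, one finds $b(x)=1/x$.

We write $Q[\beta]={}^t\beta Q\beta$.

**1.1. Lemma.** *Let $Q_x$ be a positive definite symmetric $r\times r$ matrix, with $r\ge1$, and let $w(x)\in\mathbb R^r$. Suppose both are affine functions of $x$ with rational coefficients on an open interval. Put*
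$$b(x)=Q_x^{-1}w(x),\qquad \varphi(x)=\tfrac12Q_x[b(x)].$$

1. *One has $\varphi''(x)=Q_x[b'(x)]$.*
2. *For rational $x_0$, there is a non-zero $\kappa\in\mathbb Z^r$ such that $\kappa\cdot(b(x)-b(x_0))=O(|x-x_0|^r)$.*

*Proof.* Differentiating $Q_xb=w$ gives $Q_xb'=w'-Q'b$. Also $\varphi'=w'\cdot b-\frac12Q'[b]$. Hence $\varphi''=(w'-Q'b)\cdot b'=Q_x[b']$.

For the second assertion, choose $\kappa$ orthogonal to the $r-1$ rational vectors $b'(x_0),\dots,b^{(r-1)}(x_0)$. ∎

Suppose that $r=g$, $b(x_0)=0$ and $b'(x_0)\ne0$. On the interval $|x-x_0|<1/M$, the first $\delta M^g$ multiples of $P$ stay in a slab of width $O(\delta)$. The measure $\varphi''dx$, which will govern the small points, gives this interval a mass of order $1/M$.

## 2. Technical preliminaries

### 2.1. Reductions

The hypothesis of the theorem and the two alternatives are unchanged if we replace $S$ by a finite cover or a dense open subset, $\mathcal A$ by an isogenous scheme, $P$ by a non-zero multiple, or $L$ by another bundle of the same kind.

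We may therefore assume that everything is defined over a number field $K$, that $S$ is affine, and that $\mathcal A$ has constant $12$-torsion and a principal polarization. We take for $L$ the square of the restriction of the Poincaré bundle to the graph of this polarization. It is very ample and normally generated on the fibres.

Choose generators $X_0,\dots,X_a$ of the $\mathcal O(S)$-module $H^0(\mathcal A,L)$, enough of them to define an immersion $\mathcal A\to\mathbb P^a_K$. After shrinking $S$ we have the following data, with coefficients in $\mathcal O(S)$:

- forms of degree $4$ expressing the sections $[2]^*X_i$ of $[2]^*L\simeq L^4$;
- a finite complete system of addition laws $\mathsf a(X,X')$ of some bidegree $(d,d)$: each represents the sum where it is non-zero, and they have no common zero;
- étale parameters $z=(z_1,\dots,z_g)$ along the zero section, a vector of power series $e(z)$ with one entry equal to $1$ parametrizing the formal group, and the power series $[2](z)$.

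For $y\in A(\overline{\mathbb Q}(S))$, let $h_{\rm geo}(y)$ be the degree of the corresponding morphism $\bar S\to\mathbb P^a$. It differs by a bounded amount from a quadratic form $\hat h_{\rm geo}$.

Throughout, $C$ and $c$ denote positive constants depending only on the fixed data. Their values may change from line to line.

### 2.2. Local estimates

A *place* means an embedding $\sigma:\overline{\mathbb Q}\to\mathbb C_\ell$, with $\ell$ prime or $\infty$. If $f(\sigma)$ depends only on the restriction of $\sigma$ to a number field $K'$, put
$$\int f=\sum_\ell\frac1{[K':\mathbb Q]}\sum_{\sigma:K'\to\mathbb C_\ell}f(\sigma).$$
Norms on $L$ are always the canonical ones. For a non-zero $\xi\in L_y$, one has $\int\log\|\xi\|=-\hat h(y)$.

Embed $S$ as a closed curve in an affine space, and put
$$\lambda(s)=\log^+|\sigma s|+\gamma_\ell .$$
Here $\gamma_\ell=1$ on a sufficiently large finite set of $\ell$ containing $\infty$, and $\gamma_\ell=0$ otherwise. Then $\int\lambda(s)=h(s)+O(1)$, where $h$ is the Weil height. The following estimates hold at all places and on all fibres:
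$$\Bigl|\log\max_i\|X_i(y)\|\Bigr|\le C\lambda(s),\tag{1}$$
$$\Bigl|\log\max_{\mathsf a}|\mathsf a(\tilde y,\tilde y')|\Bigr|\le C\lambda(s).\tag{2}$$
In (2), $\tilde y$ and $\tilde y'$ are coordinate vectors of norm $1$ of points of $\mathcal A_s$. Both estimates follow from the Nullstellensatz, applied to the doubling forms and to the addition laws. For (1) one also uses Tate's telescoping sum.

By the implicit function theorem, in the form of Eisenstein's estimates, the coefficients of $z^\alpha$ in $e(z)$ and $[2](z)$ have absolute value at most $\exp(C(1+|\alpha|)\lambda(s))$. As functions on $\bar S$, they have poles of order at most $C(1+|\alpha|)$.

Let $M$ be a power of $2$, and let $C_0$ be a sufficiently large constant. Let $\mathbb B_s\subset\mathcal A_s$ be the image under $e$ of the open polydisc of radius $\exp(-C_0\lambda(s))$ at a finite place, and of radius $M^{-2}\exp(-C_0\lambda(s))$ at an infinite place.

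**2.2.1. Lemma.** *Let $k=D(1+M^2)$. Let $F$ be a section of $L^k$ on $\mathcal A_s$ which vanishes to order exactly $\nu$ at $y$. Let $\xi\in L_y^k$ be a coefficient of degree $\nu$ in the expansion of $F(y+e(z))$. At a finite place,*
$$\log\|\xi\|\le\log\sup_{y+\mathbb B_s}\|F\|+C(D+\nu)\lambda(s).$$
*At an infinite place the same holds with the additional term $2\nu\log M$.*

*Proof.* For $|z|<\exp(-C_0\lambda(s))$, one has $|[2](z)|\le|z|$ at a finite place and $|[2](z)|\le3|z|$ at an infinite place. On the polydisc defining $\mathbb B_s$, both $e(z)$ and $e([M](z))$ therefore converge and have norm at most $\exp(C\lambda(s))$.

By (1) and (2), a suitable vector $\mathsf a(\tilde y,e(z))$ defines an analytic section of $L^{-1}$ along $y+e(z)$ whose norm is at most $\exp(C\lambda(s))$ everywhere and at least $\exp(-C\lambda(s))$ at $z=0$. In the same way we obtain a section of $L^{-1}$ along $My+e([M](z))$.

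The isomorphism $L^k\simeq L^D\otimes[M]^*L^D$ is an isometry. Pair $F$ with the $D$-th powers of the two sections just constructed. This gives an analytic function of $z$, and Cauchy's inequality for its coefficients of degree $\nu$ is the assertion. ∎

The lemma remains true after tensoring by a fixed normed line.

## 3. Uniformization over annuli

### 3.1. Raynaud extensions

Fix an embedding $K\to\mathbb C_p$, with valuation $v$ normalized by $v(p)=1$. For a vector $\xi$ in a normed line, write $v(\xi)=-\log_p\|\xi\|$. We enlarge $K$ finitely many times without further mention.

Use a toroidal compactification of the moduli space of level $3$ or $4$, the level being prime to $p$ [FC, IV]. By semistable reduction for curves, there is a semistable model $\mathfrak S$ of $\bar S$ over $\mathcal O_v$ which maps to this compactification, and on which the points of $\bar S\setminus S$ specialize to distinct smooth points. Thus $\mathcal A$ extends to a semi-abelian scheme $\mathcal G$ over $\mathfrak S$.

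Let $R$ be the completed local ring at a closed point of the special fibre. The corresponding residue domain is an open annulus or an open disc. If it is a disc, remove its point of $\bar S\setminus S$, or any one algebraic point if it has none. We obtain an open annulus $\mathcal U\subset S^{\rm an}$ with coordinate $t$. Put $x=v(t)$.

We use the theory of degeneration over $R$ in the following form. See [FC, II, III and VI.1] and [BL], and [Gu2, §4] for the metric.

**(U1)** There is an extension $0\to\mathbb G_m^r\to\tilde G\to B\to0$ over $R$, with $B$ an abelian scheme. Over $\mathcal U$ there is a homomorphism $\Psi:\tilde G^{\rm an}\to\mathcal A^{\rm an}$ which is a topological covering. Its kernel $Y$ is a lattice of sections whose images in $B$ come from $B(R)$.

**(U2)** Let $w:\tilde G^{\rm an}\to\mathbb R^r$ be the valuation homomorphism. There is a positive definite symmetric matrix $Q_x$, affine in $x$ with rational coefficients, such that $\beta=Q_x^{-1}w$ maps $Y$ isomorphically onto a fixed lattice in $\mathbb Z^r$. A point $\Psi(y)$ has non-singular reduction if and only if $\beta(y)\in\beta(Y)$.

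**(U3)** The bundle $\Psi^*L$ is the pull-back of a line bundle $L_B$ on $B$. Its canonical valuation is the model valuation of $L_B$ plus $\frac12Q_x[\beta]$.

Let $\mathcal D\subset\tilde G^{\rm an}$ be the inverse image of the residue class of the origin of $B$. Choose formal parameters $\zeta=(\zeta_1,\dots,\zeta_{g-r})$ along the zero section of $B$. Over the formal completion, trivialize $\tilde G$ compatibly with its identity, and trivialize $L_B$. Then
$$\mathcal D=\mathcal U\times\mathbb G_m^r\times\{v(\zeta)>0\},$$
with coordinates $(t,u,\zeta)$ and with $w=v(u)$. On $\mathcal D$, the bundle $\Psi^*L$ has a generator of valuation $\frac12Q_x[\beta]$. For $\eta>0$, the condition that $v(\zeta_i)\ge\eta$ for all $i$, written $v(\zeta)\ge\eta$, defines a subgroup of each fibre. This condition is empty when $r=g$.

The residue field of $R$ is finite. Hence the periods which lie in $\mathcal D$ form a subgroup of finite index in $Y$. Let $\Lambda\subset\mathbb Z^r$ be its image under $\beta$.

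Since $\mathcal U$ is simply connected, $P$ lifts to a section $\tilde P$ of $\tilde G^{\rm an}$. The reduction of $\tilde P$ in the closed fibre of $B$ is constant. Indeed, semistable models of closed annuli have rational components, and an abelian variety contains no rational curve. This reduction is a torsion point, so after replacing $P$ by a multiple we may assume that $\tilde P$ takes values in $\mathcal D$.

The functions $u_i(\tilde P)$ are units on an annulus. Thus $w(\tilde P)$ is affine in $x$ with rational coefficients. We put $b(x)=\beta(\tilde P)$ and define $\varphi$ as in Lemma 1.1. By (U3), the bundle $P^*L$ has a generator of valuation $\varphi(x)$ on $\mathcal U$.

**3.1.1. Proposition.** *Suppose that* (b) *fails. After replacing $P$ by a multiple, one can choose $v$, $\mathcal U$, $\tilde P$ and a rational number $x_0$ so that $b(x_0)=0$ and $b'(x_0)\neq0$.*

*Proof.* Groups of components are finite, so a multiple of $P$ is a section of the semi-abelian extension of $\mathcal A$ over $\bar S$. Spreading out shows that this multiple satisfies the condition in (b) away from finitely many places of $K$. Hence the condition fails, for every $n$, above a single place $v$.

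Take the model $\mathfrak S$ at this place. By finiteness of the groups of components at the generic points of its special fibre, a multiple of $P$ is a section of $\mathcal G$ outside finitely many closed points of that fibre. This multiple has non-singular reduction at every $s$ which does not specialize to one of these points.

Consider the annuli attached to these finitely many points. If $b$ were constant on each of them, its values would be rational. By (U2), a further multiple of $P$ would then have non-singular reduction on all these annuli. The finitely many removed centres only require another multiple. This contradicts the choice of $v$.

So $b'(x_0)\ne0$ at a rational $x_0$ on one of the annuli. The vector $b(x_0)$ is rational. Multiply $P$ so that $b(x_0)\in\Lambda$, and subtract the corresponding period from $\tilde P$. ∎

### 3.2. The distribution of small points

We use two further results.

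**(S)** Silverman [Si]: if $\hat h_{\rm geo}(P)>0$, then $h(s)$ is bounded on every set on which $\hat h(P(s))$ is bounded.

**(E)** Yuan and Zhang [YZ, §§5.4, 6.1 and 6.2]: the bundle $\bar L_P$ is a nef adelic line bundle on $S$, of geometric degree $\hat h_{\rm geo}(P)$. Its curvature on the Berkovich curve at $v$ is a positive measure of mass at most this degree. Locally, the curvature is the Laplacian of the valuation of a generator, up to a positive normalizing factor. Suppose that the degree is positive and that $s_i$ are distinct points with $\hat h(P(s_i))\to0$. Then their Galois orbits over $K$ converge, against compactly supported continuous functions, to the curvature divided by the degree.

On the annulus of Proposition 3.1.1, the curvature is a positive multiple of $\varphi''dx$ on the skeleton. By Lemma 1.1, $\varphi''(x_0)>0$. We obtain:

**3.2.1. Corollary.** *Suppose that* (b) *fails. Then $\hat h_{\rm geo}(P)>0$. Let $s_i$ be distinct points with $\hat h(P(s_i))\to0$. Then $h(s_i)$ is bounded. Moreover, there is $c>0$ with the following property. For every large $M$ and every $i$ large enough in terms of $M$, a proportion at least $c/M$ of the embeddings $K(s_i)\to\mathbb C_p$ extend the given embedding of $K$ and send $s_i$ to a point of $\mathcal U$ with $|x-x_0|<1/M$.*

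## 4. A zero estimate

In this section we work on $A\subset\mathbb P^a$ over $\overline{\mathbb Q}(S)$. A form has *height at most $H$* if, after scaling, its coefficients are sections of a line bundle of degree at most $H$ on $\bar S$.

**4.1. Proposition.** *Suppose that $g\ge2$, that $P$ generates, and that $\hat h_{\rm geo}(P)>0$. Let $F$ be a form of degree $k$ and height at most $\mu k$ which is non-zero on $A$. Let $1\le T\le k$ be an integer, and put $q=k/T$. If $F|_A$ vanishes to order greater than $gT$ at $nP$ for $0\le n\le N$, then*
$$N^3\le C\,q^g\,(\mu+q^{2g-2}).$$

*Proof.* Put $N_1=\lceil(dq)^{g-1}\deg A\rceil$. If $N\le2gN_1$, the conclusion is immediate. Assume therefore that $N>2gN_1$.

*Step 1: the linear systems.* Over an algebraic closure of $\overline{\mathbb Q}(S)$, define for $0\le j\le g$
$$Z_j=\{y\in A:\operatorname{ord}_{y+nP}F>jT\ \text{ for }0\le n\le jN_1\}.$$
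For each $n$, choose an addition law $\mathsf a_n$ which is non-zero at $(nP,0)$, and put $Y_n(z)=\mathsf a_n(nP,e(z))$. Let $\mathcal W_j$ be the set of coefficients of $z^\alpha$, with $|\alpha|\le jT$, in the series
$$F\bigl(\mathsf a(X,Y_n(z))\bigr),$$
where $0\le n\le jN_1$ and $\mathsf a$ runs through the addition laws. These coefficients are forms of degree $dk$ in $X$.

Locally on $A$, each series is a multiple of $F(X+nP+e(z))$, and for some $\mathsf a$ the multiplier is a unit. Consequently:

- the common zero set of $\mathcal W_j$ on $A$ is $Z_j$;
- every form in $\mathcal W_j$ vanishes to order greater than $T$ at every point of $Z_{j+1}+nP$, for $0\le n\le N_1$.

Each form is linear in the coefficients of $F$ and homogeneous of degree $d^2k$ in the coordinates of $nP$. The addition laws and the coefficients of $e(z)$ contribute poles of total degree $O(k+|\alpha|)=O(k)$. Thus the forms in $\mathcal W_j$ have height at most $Ck(\mu+N_1^2)$.

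*Step 2: the set $Z_{g-1}$ is finite.* Suppose not. The dimensions of the $g$ decreasing sets $Z_0,\dots,Z_{g-1}$ then lie between $1$ and $g-1$. Two consecutive sets $Z_j$ and $Z_{j+1}$ therefore have the same dimension $g-\gamma$, with $1\le \gamma\le g-1$.

Let $V$ be a component of $Z_{j+1}$ of this dimension. The translates $V+nP$, for $0\le n\le N_1$, are components of $Z_j$. They are distinct, because the stabilizer of $V$ is a proper algebraic subgroup and $P$ generates.

A choice of $\gamma$ general linear combinations of $\mathcal W_j$ meets $A$ properly. The intersection multiplicity along each $V+nP$ is at least $T^\gamma$ [Fu, §12.4]. Bézout's theorem gives
$$(N_1+1)T^\gamma\le(dk)^\gamma\deg A,$$
contrary to the choice of $N_1$.

*Step 3: the degrees of the curves.* Let $\bar{\mathcal A}$ be the closure of $\mathcal A$ in $\mathbb P^a\times\bar S$. Denote by $\mathsf h$ the hyperplane class and by $\mathsf f$ the class of a fibre. By Riemann–Roch on $\bar S$, the forms of $\mathcal W_{g-1}$ can be scaled to be sections of one line bundle, of numerical class
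$$W=dk\,\mathsf h+H\mathsf f,\qquad 0\le H\le Ck(\mu+N_1^2).$$

Starting from $\bar{\mathcal A}$, intersect successively with $g$ general $\overline{\mathbb Q}$-linear combinations of these sections, discarding vertical components after each step. By Step 2, each intersection is proper. We obtain an effective horizontal one-cycle $\Gamma$. Since $W$ and $\mathsf h$ are nef,
$$\Gamma\cdot\mathsf h\le\bar{\mathcal A}\cdot W^g\cdot\mathsf h\le Ck^g(\mu+N_1^2).$$

For $0\le n\le N/2$, the point $nP$ lies in $Z_g$. By Step 1, its closure occurs in $\Gamma$ with multiplicity at least $T^g$. These points are distinct, so
$$T^g\sum_{0\le n\le N/2}h_{\rm geo}(nP)\le Ck^g(\mu+N_1^2).$$
Finally, $h_{\rm geo}(nP)\ge n^2\hat h_{\rm geo}(P)-C$ and $N_1\le Cq^{g-1}$. The proposition follows. ∎

## 5. Proof of the main theorem

Suppose that (a) and (b) both fail. Choose distinct points $s_i$ with $\hat h(P(s_i))\to0$. Take the data of Proposition 3.1.1, and arrange that $\gamma_p=1$ in §2.2.

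### 5.1. The parameters

Fix a compact interval $J$ with rational endpoints, contained in the range of $x$ and having $x_0$ in its interior. Let $\mathcal U_J$ be the corresponding closed annulus. The function $\lambda$ is bounded on $\mathcal U_J$.

Choose $\eta>0$ such that, over $\mathcal U_J$, the section $\tilde P$ and the periods indexed by $\Lambda$ satisfy $v(\zeta)\ge\eta$. It suffices to check this on finitely many generators. Since $\Psi$ is a local isomorphism and $\mathcal U_J$ is compact, we can enlarge $C_0$ so that
$$\mathbb B_s\subset\Psi\{\beta=0,\ v(\zeta)\ge\eta\}\qquad(s\in\mathcal U_J).\tag{3}$$

We will choose, in this order, a small $\delta>0$, a large power $M$ of $2$, a large integer $D$, and a large index $i$. The constants $C$ and $c$ do not depend on these choices. Put
$$k=D(1+M^2),\qquad m=DM^4,\qquad \Delta=\delta^2k,\qquad N=\lfloor\delta M^g\rfloor,$$
$$I=\{x:|x-x_0|<1/M\}.$$

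Let $\Omega\subset\mathbb R^r$ be a bounded fundamental domain for $\Lambda$. If $r<g$, put $\Omega_\delta=\Omega$. If $r=g$, Lemma 1.1 gives $\kappa$ and $C_1$ with $|\kappa\cdot b(x)|\le C_1M^{-g}$ on $I$. In this case put
$$\Omega_\delta=\{\beta\in\Omega:\operatorname{dist}(\kappa\cdot\beta,\mathbb Z)\le C_1\delta\}.$$
In both cases, define
$$\mathcal R=\{x\in I,\ \beta\in\Omega_\delta,\ v(\zeta)\ge\eta\}\subset\mathcal D.$$
For $x\in I$ and $0\le n\le N$, the representative of $nb(x)$ in $\Omega$ lies in $\Omega_\delta$. Together with (3), this gives
$$nP(s)+\mathbb B_s\subset\Psi(\mathcal R)\qquad(x(s)\in I,\ 0\le n\le N).\tag{4}$$

### 5.2. Construction of an auxiliary section

Consider the immersion
$$\mathcal A\longrightarrow(\mathbb P^a)^3,\qquad y\in\mathcal A_s\longmapsto\bigl(y,\ My,\ M^2P(s)\bigr).$$
By the theorem of the cube, a form of tridegree $(D,D,D)$ defines a section on $\mathcal A$ of
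$$\mathcal L=L^k\otimes(P^*L)^m.$$

**5.2.1. Proposition.** *For $M$ and then $D$ large enough, there is such a form $F$, with coefficients in $\mathbb Z$ and non-zero on $\mathcal A$, with the following properties.*

1. *Its coefficients have absolute value at most $\exp(C\delta\Delta/M)$.*
2. *One has $v(F)\ge\Delta$ on $\Psi(\mathcal R)$.*

*Proof.* *The unknowns.* Let $\mathsf h_1,\mathsf h_2,\mathsf h_3$ be the three hyperplane classes on the closure of the image. They are nef, and
$$\mathsf h_2^g\mathsf h_3=M^{2g}\deg A\cdot h_{\rm geo}(M^2P)\ge cM^{2g+4}.$$
By the asymptotic formula for the Hilbert function, for large $D$ there are
$$E\ge c\,k^gm$$
monomials of tridegree $(D,D,D)$ which are linearly independent on $\mathcal A$. We seek $F$ among their integral linear combinations.

*The expansion.* Use the generators of $\Psi^*L$ and $P^*L$ from §3.1. Any such $F$ becomes an analytic function
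$$\sum_{j\in\mathbb Z^r,\ l\in\mathbb Z,\ \alpha\in\mathbb N^{g-r}}a_{j,l,\alpha}\,u^jt^l\zeta^\alpha,\qquad a_{j,l,\alpha}\in K_v,$$
times a generator of valuation $\frac k2Q_x[\beta]+m\varphi(x)$. Put
$$\psi_{j,l}(x)=lx+m\varphi(x)-\frac1{2k}Q_x[j],\qquad \psi^0_{j,l}=\min_J\psi_{j,l}.$$
Completing the square shows that the term of index $(j,l,\alpha)$ has canonical valuation
$$v(a_{j,l,\alpha})+\psi_{j,l}(x)+\frac k2Q_x[\beta+j/k]+v(\zeta^\alpha).\tag{5}$$

By (1), $v(F)\ge-CD$ over $\mathcal U_J$. Cauchy's inequalities give the same bound for each term. Take $\beta=-j/k$, let $v(\zeta)$ tend to $0$, and minimize over $x\in J$. We obtain
$$v(a_{j,l,\alpha})+\psi^0_{j,l}\ge-CD\ge-\Delta,\tag{6}$$
where the last inequality holds for large $M$.

Call an index *significant* if, for some $x\in I$ and $\beta\in\Omega_\delta$,
$$\bigl(\psi_{j,l}(x)-\psi^0_{j,l}\bigr)+\frac k2Q_x[\beta+j/k]+\eta|\alpha|<2\Delta.\tag{7}$$
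By (5) and (6), the other terms have valuation at least $\Delta$ on $\mathcal R$.

*The number of significant indices.* The three summands in (7) are non-negative, so each is less than $2\Delta$. The second gives $|\beta+j/k|\le C\delta$, and the third gives $|\alpha|\le C\delta^2k$.

If $r=g$, the point $-j/k$ lies in a bounded set, within $C\delta$ of one of a bounded number of parallel hyperplanes. There are thus at most $C\delta k^g$ choices of $j$. If $r<g$, there are at most $Ck^r(\delta^2k)^{g-r}$ choices of $(j,\alpha)$. In both cases, for large $D$, the number of pairs $(j,\alpha)$ is at most $C\delta k^g$.

Now fix $j$. Since $Q_x$ is affine in $x$, we have $0\le\psi_{j,l}''=m\varphi''\le Cm$ on $J$. Let $x$ be as in (7), and compare $\psi_{j,l}(x)$ with $\psi_{j,l}(x\pm1/M)$. This gives
$$\frac{|\psi_{j,l}'(x)|}{M}\le2\Delta+\frac{Cm}{M^2}\le\frac{Cm}{M^2}.$$
Hence $|\psi_{j,l}'(x_0)|\le Cm/M$, which leaves at most $Cm/M$ values of $l$. The number of significant indices therefore satisfies
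$$E'\le C\delta\,k^gm/M.$$

*The congruences.* For every significant index, we require
$$v(a_{j,l,\alpha})+\psi^0_{j,l}\ge\Delta.$$
By (5), these conditions imply property 2. By (6), each says that a linear function of $F$ vanishes in a finite group of order at most $\exp(C\Delta)$. The pigeonhole principle gives a non-zero solution whose coefficients have absolute value at most
$$\exp(C\Delta E'/E)\le\exp(C\delta\Delta/M).\qquad∎$$

### 5.3. Vanishing along the multiples of $P$

**5.3.1. Lemma.** *For $\delta$ small enough, there is $c_\delta>0$ such that, for large $M$ and then large $D$, the restriction $F|_A$ vanishes to order at least*
$$c_\delta\,\frac{k}{M\log M}$$
*at $nP$, for every $0\le n\le N$.*

*Proof.* Fix $n$, and let $\nu$ be the order of $F|_A$ at $nP$. For all but finitely many $s$, the restriction of $F$ to $\mathcal A_s$ has order exactly $\nu$ at $y=nP(s)$. Take $s=s_i$ with $i$ large, and choose a non-zero leading coefficient $\xi\in\mathcal L_y$. Then
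$$\int\log\|\xi\|=-(kn^2+m)\,\hat h(P(s_i)).\tag{8}$$

We bound the left side with Lemma 2.2.1. By (1), at every finite place
$$\log\sup_{\mathcal A_s}\|F\|\le CD\lambda(s).$$
At an infinite place, the same bound holds with the additional term $C\delta\Delta/M$. Here the logarithm of the number of monomials is absorbed in $CD$.

At the places singled out in Corollary 3.2.1, inclusion (4) and Proposition 5.2.1 give the stronger bound
$$\log\sup_{y+\mathbb B_s}\|F\|\le-\Delta\log p.$$
These places have total weight at least $c/M$. Moreover, $\int\lambda(s_i)$ is bounded independently of $i$. Summing over all places gives
$$\int\log\|\xi\|\le-\frac{c\Delta}{M}+\frac{C\delta\Delta}{M}+CD+C\nu\log M.$$

Let $i\to\infty$. By (8), the left side tends to zero. Choose $\delta$ with $C\delta\le c/4$. Since $D\le\Delta/(\delta^2M^2)$, we also have $CD\le c\Delta/(4M)$ for large $M$. Therefore
$$C\nu\log M\ge\frac{c\,\delta^2k}{2M}.\qquad∎$$

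### 5.4. End of the proof

Fix $\delta$ as in Lemma 5.3.1. Constants may now depend on it.

Iterating the doubling forms represents $[M]$ by forms of degree $M^2$ whose coefficients have a common polar divisor of degree $O(M^2)$. Also $h_{\rm geo}(M^2P)=O(M^4)$. Substituting these into $F$, we see that $F|_A$ is represented by a form of degree $k$ and height at most
$$CD(M^2+M^4)\le CM^2k.$$

Apply Proposition 4.1 with $\mu=CM^2$ and
$$T=\Bigl\lfloor\frac{c_\delta\,k}{(g+1)M\log M}\Bigr\rfloor .$$
For large $D$, one has $T\ge1$ and $q\le CM\log M$. Since $N=\lfloor\delta M^g\rfloor$, we obtain
$$M^{3g}\le C(M\log M)^g\bigl(M^2+(M\log M)^{2g-2}\bigr).\tag{9}$$
For $g\ge2$, the right side is $O\bigl((M\log M)^{3g-2}\bigr)$. This is impossible for large $M$, and the main theorem is proved. ∎

**5.4.1. Remark.** For $g=1$, inequality (9) is true. This agrees with the existence of infinitely many torsion specializations in that case.

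## 6. Applications

### 6.1. A criterion on one fibre

**6.1.1. Corollary.** *Suppose that $g\ge2$ and that $P$ generates. Suppose that $\mathcal A$ extends to a semi-abelian scheme over a point $s_0\in\bar S\setminus S$, with fibre $G_0$, and that $P$ extends to a section. If $P(s_0)$ lies in no compact subgroup of $G_0(K_v)$, for some finite place $v$ of a field of definition $K$, then* (a) *holds.*

*When $G_0=\mathbb G_m^g$, the last hypothesis says that some coordinate of $P(s_0)$ is not an algebraic unit.*

*Proof.* The hypothesis is preserved by the reductions of §2.1. Suppose that (b) holds with the integer $n$, and use the model $\mathcal G\to\mathfrak S$ of §3.1. For algebraic points $s\in S(K_v)$, the point $nP(s)$ belongs to the compact set $\mathcal G(\mathcal O_v)$. Let $s$ tend to $s_0$. Then $nP(s_0)$ belongs to the compact group $\mathcal G_{s_0}(\mathcal O_v)$, contrary to the hypothesis. The main theorem now gives (a). ∎

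### 6.2. Simple families in every dimension

Let $g\ge2$, and put $f(x)=\prod_{i=2}^{g+1}(x-i^2)$. Consider the curves of genus $g$
$$C_t:\qquad y^2=(1-t)\,x f(x)^2+t\,(x^{2g+1}-x-1).$$
Make the base change $t=(f(1)^2-s^2)/(f(1)^2+1)$, so that $(1,s)$ lies on $C_t$. Let $P(s)$ be the class of $(1,s)-\infty$ in the Jacobian.

**6.2.1. Corollary.** *The generic Jacobian is geometrically simple. There is $\epsilon_g>0$ such that $\hat h(P(s))\ge\epsilon_g$ for all but finitely many $s\in\overline{\mathbb Q}$.*

*Proof.* The polynomial $x^{2g+1}-x-1$ has Galois group $S_{2g+1}$ [Os]. By Zarhin's theorem [Za], the Jacobian of $C_1$ has geometric endomorphism ring $\mathbb Z$. The generic Jacobian is therefore geometrically simple.

The curve $C_0$ is irreducible and nodal. Its normalization has coordinate $\xi$, with $x=\xi^2$ and $y=\xi f(\xi^2)$. The nodes identify $\xi=i$ with $\xi=-i$ for $2\le i\le g+1$. Its generalized Jacobian is thus $\mathbb G_m^g$. At $s=f(1)$, the section specializes to
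$$\Bigl(\frac{1-i}{1+i}\Bigr)_{2\le i\le g+1}.$$
The first coordinate is $-1/3$, which is not a unit. In particular $P$ is not torsion, so it generates. Corollary 6.1.1 applies. ∎

### 6.3. The intersection bundle

For a nef adelic line bundle of positive geometric degree on a curve, the fundamental inequality [YZ, §5.3] bounds the arithmetic self-intersection below by a positive multiple of the essential minimum. Together with Corollary 3.2.1, the main theorem therefore gives:

**6.3.1. Corollary.** *If $g\ge2$, $P$ generates and* (b) *fails, then*
$$\widehat{\deg}\,\langle\bar L_P,\bar L_P\rangle>0 .$$
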